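# Exotic invertible K(n)-local spectra exist at every height n ≥ 1 + √(2p−2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hopkins, Mahowald and Sadofsky showed that the exotic $K(n)$-local Picard group $\kappa_n$ vanishes when $p\ge5$ and $n\le\sqrt{2p-2}$. We prove that $\kappa_n\ne0$ for every odd prime $p$ and every $n\ge 1+\sqrt{2p-2}$. This decides whether exotic invertible spectra exist at all but at most one height for each prime.

## 1. Introduction

Let $\kappa_n$ be the group of invertible $K(n)$-local spectra whose Morava module is isomorphic to that of the sphere. Barthel, Schlank, Stapleton and Weinstein [BSSW] computed the algebraic part of Hopkins' Picard group. At odd primes, $\kappa_n$ is the part that remains. The most basic question about it is when it is zero.

**Previous results.**

- $\kappa_n=0$ if $n^2\le 2p-2$ and $(p-1)\nmid n$ [HMS, Prop. 7.5].
- At $p=2$, $\kappa_n\neq0$ for all $n$ [HLS], and $\kappa_2$ is computed in [BBG+].
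- At odd primes, $\kappa_{p-1}\ne0$ [BGHS]. At $p=3$, $\kappa_2=(\mathbb Z/3)^2$ [GHMR].

In all these nonvanishing results the Morava stabilizer group contains an element of order $p$. To my knowledge, no exotic element was known when $(p-1)\nmid n$, or at an odd prime at any height other than $p-1$.

**Theorem.** *Let $p$ be odd and $(n-1)^2\ge 2p-2$.*

*(a) $\kappa_n\ne0$.*

*(b) If $n\le p-2$, then $\kappa_n$ surjects onto $(\mathbb Z/p)^r$, where $r\geq 1$ is the number of subsets of $\{1,3,\dots,2n-3\}$ with sum $2p-2$.*

*(c) If $n\ne p-1$, some element of $\kappa_n$ is not the localization of any invertible $E(n)$-local spectrum.*

So the vanishing range of [HMS] is sharp to within one height. For example, at $p=3$ we have $\kappa_n\ne0$ exactly when $n\ge2$, and at $p=19$ exactly when $n\ge7$.

I do not decide the height with $\sqrt{2p-2}<n<1+\sqrt{2p-2}$, when there is one. In the first such case, $(p,n)=(5,3)$, Culver and Zhang [CZ] show that a form of the chromatic vanishing conjecture implies $\kappa_3=0$.

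**Method and credit.** The starting point is the strategy of Beaudry, Goerss and Henn [BGH, §§7–8]. Using an idea of Hopkins, they control cohomology classes with *constant* coefficients by comparison with the trivial action on the sphere. They then detect these classes, multiplied by the image of $J$, after inverting $v_1$. We apply the same comparison to spectra of units. It turns suitable constant classes $y$ of degree $2p-2$ into invertible spectra with invariant $\alpha_1y$ (§2). This is a variant of the $J$-construction of [BBG+], which uses representations of finite quotients.

To prove $\alpha_1y\ne0$ we use the Lubin–Tate and Drinfeld towers, following [BSSW]. Related characteristic $p$ constructions and weight arguments appear in two works on chromatic splitting: [BMR+] in coheight one, and [OAI] for $n\le p-2$. In that range [OAI] computes $L_{K(1)}L_{K(n)}S$ in terms of constant classes, which overlaps with the cohomological input of §§4 and 6. Our proofs use neither work, and our detection theorem holds at every height.

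**Notation.** Throughout, $p$ is odd, $q=2p-2$, $n\geq2$ and $m=n-1$. Let $\Gamma$ be the Honda formal group of height $n$ and $E$ its Morava $E$-theory over $\mathbb F_{p^n}$. Put
$$\mathbb S=\operatorname{Aut}\Gamma=\mathcal O_D^\times,\qquad \mathbb G=\mathbb S\rtimes \operatorname{Gal}(\mathbb F_{p^n}/\mathbb F_p)\cong D^\times/p^{\mathbb Z}.$$
Group cohomology is continuous, and $S$ is the $p$-local sphere. The generator $\alpha_1\in\pi_{q-1}S$ is detected by the Bockstein of $v_1$, also written $\alpha_1\in H^1(\mathbb G,E_q)$.

## 2. From constant classes to invertible spectra

For a profinite set $T=\lim T_i$ and a spectrum $F$, let $C^\infty(T,F)=\operatorname{colim}F^{T_i}$, and let $C(T,F)$ be its $p$-completion. Put $F^{B\mathbb G}=\operatorname{Tot}C(\mathbb G^\bullet,F)$ and $ku\langle q\rangle=\tau_{\ge q}ku$. Call $y\in H^q(\mathbb G,\mathbb Z_p)$ **liftable** if it lies in the image of
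$$\pi_0\,ku\langle q\rangle^{B\mathbb G}\longrightarrow H^q(\mathbb G,\mathbb Z_p).$$

**Proposition 1.** *There is a homomorphism $\operatorname{ev}:\kappa_n\to H^{q+1}(\mathbb G,E_q)$ whose image contains $\alpha_1y$ for every liftable $y$.*

*Proof.* **The invariant.** Let $E^\bullet=L_{K(n)}E^{\wedge\bullet+1}$, so $\pi_*E^\bullet$ is the complex of continuous cochains of $\mathbb G$ in $E_*$. The $K(n)$-local category satisfies descent along $E$ [Ma, §10]. Hence $\pi_{-1}\operatorname{Tot}gl_1E^\bullet$ is the group of invertible spectra with even Morava module. Its map to $H^1(\mathbb G,E_0^\times)$ records that module.

The group $H^0(\mathbb G,E_0^\times)=\mathbb Z_p^\times$ lifts to units of the $K(n)$-local sphere. The central subgroup $\mu_{p-1}$ forces $H^*(\mathbb G,E_t)=0$ for $0<t<q$. Therefore
$$\kappa_n\cong\pi_{-1}\operatorname{Tot}\tau_{\ge q-1}gl_1E^\bullet .$$
Define $\operatorname{ev}$ as the projection to $\pi_{-1}\operatorname{Tot}\tau_{[q-1,q]}gl_1E^\bullet=H^{q+1}(\mathbb G,E_q)$.

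**Constants.** For finite $T$, the ring $S^T$ is étale over $S$. So for any $p$-local $\mathbb E_\infty$-ring $R$, the space of $\mathbb E_\infty$-maps $C^\infty(T,S)\to R$ is the discrete set of ring maps on $\pi_0$. The same follows for profinite $T$. Thus the inclusion of cochains with constant coefficients lifts uniquely to a map of cosimplicial $\mathbb E_\infty$-rings
$$\iota:C^\infty(\mathbb G^\bullet,S)\to E^\bullet ,$$
and $\iota$ extends over $C(\mathbb G^\bullet,S)$.

Since $\pi_iS=0$ for $0<i<q-1$, the complex $J$-homomorphism gives a map $\Sigma^{-1}ku\langle q\rangle\to\tau_{\ge q-1}gl_1S$. It is onto on $\pi_{q-1}S=\mathbb F_p\alpha_1$. The functor $\tau_{\geq q-1}gl_1$ preserves finite products and filtered colimits. Composing with $\iota$ and completing, we obtain
$$C(\mathbb G^\bullet,\Sigma^{-1}ku\langle q\rangle)\to\tau_{\ge q-1}gl_1E^\bullet,$$
and hence $J:\pi_0\,ku\langle q\rangle^{B\mathbb G}\to\kappa_n$.

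**Computing $\operatorname{ev}\circ J$.** There is a natural equivalence $\tau_{[a,2a-1]}gl_1R\simeq\tau_{[a,2a-1]}R$ for $a\geq2$ [MS, §5.2]. Since $q\le 2(q-1)-1$, it identifies $\tau_{[q-1,q]}gl_1(\iota)$ with $\tau_{[q-1,q]}\iota$. As $\pi_qS=0=E_{q-1}$, totalizing this map gives
$$\theta:H^s(\mathbb G,\pi_{q-1}S)\to H^{s+1}(\mathbb G,E_q).$$
The map $\tau_{[q-1,q]}\iota$ is linear over $\tau_{\le1}C(\mathbb G^\bullet,S)$, which is the discrete cosimplicial ring $C(\mathbb G^\bullet,\mathbb Z_p)$. So $\theta$ is $H^*(\mathbb G,\mathbb Z_p)$-linear. For $s=0$ it sends $\alpha_1$ to the class detecting it in the descent spectral sequence, namely $\alpha_1$. If $\xi$ lifts $y$, it follows that $\operatorname{ev}J(\xi)$ is a unit multiple of $\alpha_1y$. ∎

## 3. Drinfeld space and the ordinary locus

We work over $\mathbb C_p$ and trivialize Tate twists. For a locally profinite group $Q$ acting on $Y$, write $H^*_Q(Y,-)$ for the pro-étale cohomology of $[Y/Q]$. For étale sheaves on a rigid space, this is the cohomology of the equivariant étale site of [S2, §2]. Let $\mathcal O^\flat$ be the tilted structure sheaf.

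Put $G^0=\{\gamma\in GL_n(\mathbb Q_p):\det \gamma\in\mathbb Z_p^\times\}$. Let $\Omega\subset\mathbb P^m$ be the space of lines lying in no $\mathbb Q_p$-rational hyperplane. Let $\mathfrak M$ be the formal scheme of deformations of $\Gamma_{\bar{\mathbb F}_p}$ with infinite Drinfeld level structure, and let $\mathcal M$ be its perfectoid generic fibre over $\mathbb C_p$. The level structure is a tuple $x=(x_1,\dots,x_n)$ of points of the universal cover $\tilde\Gamma$. We use three known facts.

**(T1)** [SW, §§6–7] The group $\mathbb S\times G^0$ acts on $\mathcal M$ by $x\mapsto dx\gamma^{-1}$. The two period maps give
$$\mathcal X:=[\mathcal M/(\mathbb S\times G^0)]=[\mathbb P^m/\mathbb S]=[\Omega/G^0].$$

**(T2)** [SW, §7] The tautological sequences on $\mathbb P^m$ and $\Omega$ are the Hodge and Hodge–Tate sequences
$$0\to\mathcal W\to\mathcal V_{\mathbb S}\to\mathcal L\to0,\qquad 0\to\mathcal L\to\mathcal V_{G^0}\to\mathcal W\to0 .$$
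Here $\mathcal L$ is a line bundle, and $\mathcal V_{\mathbb S},\mathcal V_{G^0}$ come from the standard $n$-dimensional representations over $\mathbb C_p$.

**(T3)** [We, §2] A point of $\mathfrak M$ is the same as a tuple $x\in\tilde\Gamma^n$ whose determinant is an infinite Drinfeld level structure on the deformation of the height one group $\wedge^n\Gamma$. On $\mathcal M$ the determinant is a continuous function $\delta:\mathcal M\to\mathbb Z_p^\times$, which $(d,\gamma)$ multiplies by $\operatorname{Nrd}(d)/\det\gamma$.

Let $L=GL_m(\mathbb Z_p)\times\mathbb Z_p^\times$ and
$$P=\left\{\begin{pmatrix}g&b\\0&a\end{pmatrix}:(g,a)\in L,\ b\in\mathbb Q_p^m\right\}\subset G^0 .$$
Define $\lambda\in H^1(L,\mathbb F_p)$ by $\lambda(g,a)=(a^{p-1}-1)/p \bmod p$.

**Proposition 2.** *There is a ring homomorphism*
$$\phi:v_1^{-1}H^*(\mathbb G,E_*/p)\to H^*_P(\Omega,\mathcal O^\flat)$$
*with $\phi(v_1)=1$ and $\phi(\alpha_1)=\pm\lambda$. On $H^*(\mathbb G,\mathbb F_p)$ it is pullback along $[\Omega/P]\to\mathcal X\to B\mathbb S$.*

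*Proof.* Write $\tilde\Gamma^m_{\bar{\mathbb F}_p}=\operatorname{Spf}B$, where $B=\bar{\mathbb F}_p[[X_1^{1/p^\infty},\dots,X_m^{1/p^\infty}]]$. The tuple $(x_1,\dots,x_m,0)$ has determinant zero. In characteristic $p$, zero is a Drinfeld level structure on $\wedge^n\Gamma$. By (T3) we get a deformation $H$ of $\Gamma$ over $B$ with level structure $(x_1,\dots,x_m,0)$. It is classified by a continuous $\mathbb S$-equivariant map
$$E_0/p\to B^{GL_m(\mathbb Z_p)}.$$

For an affinoid perfectoid $\operatorname{Spa}(R,R^+)\to\mathcal M$ we have $\tilde\Gamma(R^+)=\tilde\Gamma(R^+/p)=\tilde\Gamma(R^{\flat+})$. So $x_1,\dots,x_m$ define a continuous map $B\to R^{\flat+}$. These maps are equivariant for $\mathbb S\times P$, where $P$ acts on $B$ through $g$.

At a geometric point of $\mathcal M$ the $x_i$ are linearly independent. Hence the Tate module of $H$ over the tilted field has rank $m$, so $H$ is ordinary there and $u_1\neq0$. Thus $u_1$ is invertible in $\mathcal O^\flat$. Sending $f\in E_{iq}/p$ to $f/v_1^i$ now maps continuous cochains to the Čech complex of
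$$\mathcal M\to[\mathcal M/(\mathbb S\times P)]=[\Omega/P].$$
This defines $\phi$, since internal degrees not divisible by $q$ have no cohomology.

It remains to compute $\phi(\alpha_1)$. The class $\alpha_1/v_1$ is pulled back from the stack $B\mathbb Z_p^\times$ of height one formal groups in characteristic $p$. There it is the homomorphism $a\mapsto\pm(a^{p-1}-1)/p$. So it suffices to show that the $\mathbb Z_p^\times$-torsor of trivializations of the connected part $H^\circ$ is the torsor on $[\Omega/P]$ given by $a^{\pm1}$.

We use Dieudonné theory $\mathbb D$ over perfect rings, which is an equivalence of categories [La]. On the rank one module $\wedge^n\mathbb D(H)$, Frobenius is a power of $p$ times a bijection. Since $B$ is strictly henselian, this module is canonically $\wedge^n\mathbb D(\Gamma)\otimes W(B)$. Fix an isomorphism $e:\mathbb D(\mu_{p^\infty})\cong\wedge^n\mathbb D(\Gamma)$.

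Over $B[1/u_1]$ the points $x_1,\dots,x_m$ trivialize the étale quotient of $H$. Taking determinants in the connected–étale sequence gives a unique isomorphism $\vartheta:\mu_{p^\infty}\cong H^\circ$ with
$$\vartheta\wedge x_1\wedge\dots\wedge x_m=e .$$
By this formula, an element of $\mathbb S\times P$ multiplies $\vartheta$ by $\det(g)/\operatorname{Nrd}(d)$. By (T3) it multiplies $\delta$ by $\operatorname{Nrd}(d)/(a\det g)$. So the trivialization $\delta\vartheta$ over $\mathcal M$ is multiplied by $a^{-1}$, as required. ∎

## 4. The detection theorem

**Proposition 3.** *The map $H^j(L,\mathbb F_p)\to H^j_P(\Omega,\mathcal O^\flat)$ is injective for $j<3(p-1)$.*

*Proof.* Put $\Lambda_s=p^{-s}\mathbb Z_p^m$ and $K_s=\Lambda_s\rtimes L$, so that $P=\bigcup K_s$. We work in derived categories of smooth $\mathbb F_p$-representations and use two standard facts about a compact $p$-adic Lie group $Q$.

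- For a bounded complex $V$, the groups $\operatorname{Ext}^i_Q(V,\mathbb F_p)$ are naturally profinite. So the inverse limits below are exact.
- If $Q$ is uniform, Poincaré duality gives
$$\operatorname{Ext}^i_Q(V,\mathbb F_p)\cong\operatorname{Hom}\big(H^{\dim Q-i}(Q,V),\,H^{\dim Q}(Q,\mathbb F_p)\big),\tag{1}$$
and restriction is dual to corestriction.

For locally closed $Y\subset\mathbb P^m$, let $\mathbb F_Y$ be the constant sheaf $\mathbb F_p$ on $Y$ extended by zero. Put $M(Y)=R\Gamma(\mathbb P^m,\mathbb F_Y)[2m]$.

Normalizing the last coordinate embeds $\Omega$ in $\mathbb A^m$, on which $P$ acts by $v\mapsto a^{-1}(gv+b)$. The complement $Z$ is the union of the proper $\mathbb Q_p$-rational affine subspaces. The trace identifies $M(\mathbb A^m)$ with $\mathbb F_p$, so there is an exact triangle
$$M(\Omega)\xrightarrow{\ t\ }\mathbb F_p\to M(Z).$$

**Step 1: $\operatorname{Hom}_P(M(Z),\mathbb F_p[j])=0$ for $j<3(p-1)$.**

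For $\mathbf d=(d_1<\dots<d_l)$ with $0\le d_i<m$, let $X_{\mathbf d}$ be the $p$-adic manifold of flags $V_1\subset\dots\subset V_l$ of rational affine subspaces of these dimensions. Let $\mathcal F_{\mathbf d}$ be the direct image of $\mathbb F_p$ under
$$\{(V_\bullet,v):v\in V_1\}\to\mathbb A^m,$$
extended by zero to $\mathbb P^m$. This map has profinite fibres. Orlik's fundamental complex [Or, CDHN] is the resolution
$$0\to\mathbb F_Z\to\bigoplus_{l=1}\mathcal F_{\mathbf d}\to\bigoplus_{l=2}\mathcal F_{\mathbf d}\to\cdots .$$
It is exact because its stalk at $v\in Z$ is the augmented complex of locally constant cochains on the poset of proper rational affine subspaces through $v$. That poset has a least element.

Each $V_1$ is an affine space, so $R\Gamma(\mathbb P^m,\mathcal F_{\mathbf d})=C_c^\infty(X_{\mathbf d})[-2d_1]$. Fix $\mathbf d$, and put $X=X_{\mathbf d}$ and $c=m-d_1\ge1$. It suffices to show that
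$$\operatorname{Ext}_P^i(C_c^\infty(X),\mathbb F_p)=0\quad\text{for } i=j-2c+l-1. \tag{2}$$
This group is $\lim_s\operatorname{Ext}^i_{K_s}(C^\infty(X_s),\mathbb F_p)$, where $X_s$ is the compact open $K_s$-orbit of flags with $V_1\cap\Lambda_s\neq\emptyset$.

*Suppose $(p-1)\mid c$.* Then $j<3c$, so $i<c+l-1\le\dim X$. Choose an open normal uniform subgroup $Q\subset K_s$. Its stabilizers on $X_s$ are torsion-free of dimension $\dim Q-\dim X$. By (1) and Shapiro's lemma, $\operatorname{Ext}^*_Q(C^\infty(X_s),\mathbb F_p)$ vanishes below degree $\dim X$. The Hochschild–Serre spectral sequence gives (2).

*Suppose $(p-1)\nmid c$.* The set $X_s$ fibres over the profinite set of linear flags. Its fibres are $\Lambda_s/(\Lambda_s\cap W)$, where $W$ is the direction of $V_1$. So $H^{m-k}(\Lambda_s,C^\infty(X_s))$ is the space of sections of a sheaf with stalks $H^{m-k}(\Lambda_s\cap W,\mathbb F_p)$.

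As $s$ increases, the transition maps dual to restriction are the corestrictions for $p\mathbb Z_p^{d_1}\subset\mathbb Z_p^{d_1}$. These vanish except in the top degree $d_1$. By (1), the system $\operatorname{Ext}^k_{\Lambda_s}(C^\infty(X_s),\mathbb F_p)$ therefore has zero transition maps unless $k=c$.

For $k=c$, formula (1) shows that the central subgroup $1\times\mu_{p-1}\subset L$ acts by $a^{\pm(m-d_1)}=a^{\pm c}$. This character is nontrivial, so the $L$-cohomology vanishes. The limit of the Hochschild–Serre spectral sequences gives (2).

**Step 2: if $z\in H^j(L,\mathbb F_p)$ dies in $H^j_P(\Omega,\mathcal O^\flat)$, then $z\circ t=0$.**

Exhaust $\Omega$ by increasing $K_s$-stable quasi-compact opens $U_s$. Then
$$\operatorname{Hom}_P(M(\Omega),\mathbb F_p[j])=\lim_s\operatorname{Hom}_{K_s}(M(U_s),\mathbb F_p[j]).$$
So we may fix $K=K_s$ and $U=U_s$.

Let $\varpi=p^\flat$, and let $\mathfrak m$ be the maximal ideal of $\mathcal O_{\mathbb C_p^\flat}$. Consider the étale sheaf $\mathcal E=\mathfrak m\otimes(\mathcal O^{\flat+}/\varpi^N)$ and the map $u:\mathbb F_p\to\mathcal E$ with $u(1)=\varpi^N\otimes1$. By quasi-compactness,
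$$H^j_K(U,\mathcal O^\flat)=H^j_K(U,\mathcal O^{\flat+})[1/\varpi].$$
Hence $u(z)=0$ in $H^j_K(U,\mathcal E)$ for large $N$. Equivalently, the composite
$$\mathbb F_U\to\mathbb F_p\xrightarrow{z}\mathbb F_p[j]\xrightarrow{u}\mathcal E[j]$$
is zero in the derived category of $K$-equivariant sheaves on $\mathbb P^m$.

The primitive comparison theorem [S1, Thm. 5.1], after dévissage in $N$ and tensoring with $\mathfrak m$, gives
$$R\Gamma(\mathbb P^m,\mathcal E)=R\Gamma(\mathbb P^m,\mathbb F_p)\otimes_{\mathbb F_p}\mathfrak m/\varpi^N\mathfrak m .$$
Since $\varpi^N\ne0$ in $\mathfrak m/\varpi^N\mathfrak m$, the map $R\Gamma(u)$ has a $K$-equivariant retraction. Apply $R\Gamma(\mathbb P^m,-)$ to the zero composite, then this retraction, then the trace. The result says that $z\circ t$ vanishes on $M(U)$.

Steps 1 and 2 show that $z=0$ in $H^j(P,\mathbb F_p)$. Since $L$ is a retract of $P$, we get $z=0$. ∎

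Say that $y\in H^q(\mathbb G,\mathbb Z_p)$ **matches** $w\in H^q(G^0,\mathbb F_p)$ if they have the same image in $H^q_P(\Omega,\mathbb F_p)$.

**Corollary 4.** *If $y$ matches $w$, then $\phi(\alpha_1y)=\pm\lambda\cdot w|_L$. This is nonzero if and only if $w|_{GL_m(\mathbb Z_p)}\ne0$.*

*Proof.* Restriction from $\Lambda_{s+1}$ to $\Lambda_s$ is zero on mod $p$ cohomology in positive degrees. So $H^*(P,\mathbb F_p)=H^*(L,\mathbb F_p)$, and the formula follows from Proposition 2. We have
$$H^*(L,\mathbb F_p)=H^*(GL_m(\mathbb Z_p),\mathbb F_p)\otimes\mathbb F_p[\lambda]/\lambda^2 .$$
Since $q+1<3(p-1)$, Proposition 3 applies. ∎

## 5. Heights n ≥ p − 1

Let $\rho_0:D^\times\to GL_n(\mathbb C_p)$ be the standard representation, and choose $\pi\in\mathbb C_p$ with $\pi^n=p$. Then
$$\rho(d)=\pi^{-v_p(\operatorname{Nrd}d)}\rho_0(d)$$
is a continuous representation of $\mathbb G=D^\times/p^{\mathbb Z}$ which agrees with $\rho_0$ on $\mathbb S$. We take $y$ to be its étale Chern class $c_{p-1}(\rho)$.

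We recall the definition in a form which shows that $y$ is liftable. A rank $n$ bundle on one of our stacks $\mathcal Y$ gives compatible maps $\operatorname{Spec}R\to BGL_{n,\mathbb C_p}$ for all affinoid perfectoids $\operatorname{Spa}(R,R^+)\to\mathcal Y$. By descent it gives a natural pullback
$$R\Gamma_{\text{ét}}(BGL_{n,\mathbb C_p},F)\to R\Gamma(\mathcal Y,F)$$
for each spectrum $F$ with $\bigoplus_i\pi_iF$ a finite $p$-group. The pullback extends to inverse limits of such $F$. Chern classes are the pullbacks of the generators of $H^*(BGL_{n,\mathbb C_p},\mathbb Z_p)=\mathbb Z_p[c_1,\dots,c_n]$.

This ring is concentrated in even degrees. So $c_{p-1}$ lifts through the whole Postnikov tower of $ku\langle q\rangle^\wedge_p$. For $\mathcal Y=[\operatorname{Spa}\mathbb C_p/\mathbb G]$ the target of the pullback is $F^{B\mathbb G}$. Hence $y$ is liftable.

**The case $n\ge p$.** By (T2) and the Whitney formula, $\mathcal V_{\mathbb S}$ and $\mathcal V_{G^0}$ have the same Chern classes on $\mathcal X$. So $y$ matches the class $w=c_{p-1}$ of the standard representation of $G^0$.

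Since $m\ge p-1$, the lattice $\mathbb Z_p[\zeta_p]\oplus\mathbb Z_p^{m-p+1}$ gives a subgroup $C_p\subset GL_m(\mathbb Z_p)$. If $\beta$ generates $H^2(C_p,\mathbb F_p)$, then
$$w|_{C_p}=\prod_{i=1}^{p-1}(i\beta)=-\beta^{p-1}\neq0 .$$
Corollary 4 gives $\phi(\alpha_1y)\ne0$, and Proposition 1 gives $\kappa_n\ne0$.

**The case $n=p-1$.** Here $\kappa_n\neq0$ is the theorem of [BGHS] quoted in §1.

## 6. Heights n ≤ p − 2

For $1\le k\le p-2$, let $I_k\subset GL_k(\mathbb Z_p)$ be the standard Iwahori subgroup. Put $\bar{\mathfrak g}_k=\mathfrak n\ltimes(\mathfrak{gl}_k/\mathfrak n)$ over $\mathbb F_p$, where $\mathfrak n$ consists of the strictly upper triangular matrices. A superscript $T$ denotes weight zero for the diagonal torus. We use the following results of Dotto and Le Hung [DL].

**(D1)** Restriction $H^*(GL_k(\mathbb Z_p),\mathbb F_p)\to H^*(I_k,\mathbb F_p)$ is an isomorphism. Both rings are exterior on generators of degrees $1,3,\dots,2k-1$.

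**(D2)** The Lazard spectral sequence $H^*(\bar{\mathfrak g}_k)^T\Rightarrow H^*(I_k,\mathbb F_p)$ degenerates. Equivalently, $\dim H^*(\bar{\mathfrak g}_k)^T=2^k$.

**(D3)** $\dim H^*(\mathbb S,\mathbb F_p)=2^n$.

**Lemma 5.** *Restriction $H^*(G^0,\mathbb F_p)\to H^*(GL_m(\mathbb Z_p),\mathbb F_p)$ is surjective.*

*Proof.* The group $G^0$ acts on its contractible building with a chamber as strict fundamental domain. The stabilizer of each face lies between $I_n$ and a conjugate of $GL_n(\mathbb Z_p)$, with indices prime to $p$. By (D1) and transfer, its cohomology restricts isomorphically to that of $I_n$. Hence $H^*(G^0,\mathbb F_p)=H^*(I_n,\mathbb F_p)$. It remains to treat $I_m\subset I_n$.

Give the pro-$p$ Sylow subgroups of both groups the $p$-valuation
$$\omega(g)=\min_{i,j}\big(v_p((g-1)_{ij})+(j-i)/n\big).$$
Their graded Lie algebras modulo the $p$-th power operator are $\bar{\mathfrak g}_m\subset\bar{\mathfrak g}_n$. The Lazard spectral sequence [So] comes from the induced filtration of the Iwasawa algebra, so it is natural for this inclusion. Both spectral sequences degenerate, by the dimensions in (D1) and (D2). It therefore suffices to show that $H^*(\bar{\mathfrak g}_n)^T\to H^*(\bar{\mathfrak g}_m)^T$ is onto.

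The Chevalley–Eilenberg algebra of $\bar{\mathfrak g}_k$ is generated by the entries of a strictly upper triangular matrix $\mathsf a$, the entries of a strictly lower triangular matrix $\mathsf b$, and diagonal forms $e_1,\dots,e_k$. Let $\mathsf F$ be the upper triangular part of $\mathsf{ab}+\mathsf{ba}$, including the diagonal, and put $f_j=\mathsf F_{jj}$. The differential is
$$d\mathsf a=-\mathsf a^2,\qquad d\mathsf b=\mathsf F-\mathsf{ab}-\mathsf{ba},\qquad de_j=-f_j .$$
It follows that $d\mathsf F=\mathsf{Fa}-\mathsf{aF}$, and so $d\operatorname{tr}(\mathsf{bF}^{i-1})=\operatorname{tr}\mathsf F^i=\sum_jf_j^i$. Hence
$$\xi_i=\operatorname{tr}(\mathsf{bF}^{i-1})+\sum_je_jf_j^{i-1}$$
is a cocycle of weight zero and degree $2i-1$. These cocycles are compatible with restriction from $k=n$ to $k=m$.

Take $k=m$. The product $\xi_1\cdots\xi_m$ has the top degree $m^2$, so only terms containing every $e_j$ contribute. Thus
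$$\xi_1\cdots\xi_m=\pm e_1\cdots e_m\,\Delta(f_1,\dots,f_m),\qquad\Delta(t)=\prod_{i<j}(t_i-t_j).$$
The forms $\gamma_{ij}=\mathsf a_{ij}\mathsf b_{ji}$, for $i<j$, commute and square to zero. Moreover $f_i=\sum_{j>i}\gamma_{ij}-\sum_{j<i}\gamma_{ji}$. So the coefficient of $\prod\gamma_{ij}$ in $\Delta(f)$ is
$$\prod_{i<j}(\partial_i-\partial_j)\,\Delta=m!\prod_{i=0}^{m-1}i!,$$
as one sees by expanding both Vandermonde determinants. This is nonzero modulo $p$.

A nonzero top form on a nilpotent Lie algebra is not exact. So $\xi_1\cdots\xi_m\ne0$ in cohomology, and the $2^m$ square-free monomials in the $\xi_i$ are linearly independent. By (D2) they span $H^*(\bar{\mathfrak g}_m)^T$. ∎

**Lemma 6.** *Every $w\in H^q(G^0,\mathbb F_p)$ is matched by a liftable class.*

*Proof.* Let $h=c_1(\mathcal L)$. By (T1) and the projective bundle formula,
$$H^*(\mathcal X,\mathbb F_p)=\bigoplus_{i=0}^mH^*(\mathbb S,\mathbb F_p)\,h^i .$$
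On $[\Omega/P]$, projection to the last coordinate identifies $\mathcal L$ with the line bundle of the character $a$. There $h$ is pulled back from $H^2(\mathbb Z_p^\times,\mathbb F_p)=0$. So $w$ has the same image in $H^q_P(\Omega,\mathbb F_p)$ as its $h^0$-coefficient $\bar y\in H^q(\mathbb S,\mathbb F_p)$.

By Lazard's theorem, $H^*(\mathbb S,\mathbb Q_p)$ is the Lie algebra cohomology of $D$. It has dimension $2^n$, and $D^\times$ acts trivially on it. By (D3), $H^*(\mathbb S,\mathbb Z_p)$ is therefore torsion-free, with trivial Galois action. Since $p\nmid n$, it equals $H^*(\mathbb G,\mathbb Z_p)$. Thus $\bar y$ lifts to some $y\in H^q(\mathbb G,\mathbb Z_p)$.

The Atiyah–Hirzebruch spectral sequence for $ku\langle q\rangle^{B\mathbb G}$ degenerates rationally and has a torsion-free $E_2$-page. So it degenerates, and $y$ is liftable. ∎

Lemmas 5 and 6, Corollary 4 and Proposition 1 show that the $\mathbb F_p$-vector space $\phi(\operatorname{ev}(\kappa_n))$ has dimension at least $\dim H^q(GL_m(\mathbb Z_p),\mathbb F_p)$. By (D1) this number is $r$.

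It remains to see that $r\ge1$. Our hypotheses force $m\geq3$. By induction on $m\geq 3$, the subset sums of $\{1,3,\dots,2m-1\}$ are all the integers in $[0,m^2]$ except $2$ and $m^2-2$. We have $2<q\le m^2$, and $q\ne m^2-2$ because $2p$ is not a square. This proves (b) and completes the proof of (a).

## 7. Proof of (c)

For $n\neq p-1$ we have found $X\in\kappa_n$ with $\phi(\operatorname{ev}X)\ne0$. Suppose $X=L_{K(n)}Y$, where $Y$ is an invertible $E(n)$-local spectrum. By [HS], $E(n)_*Y\cong E(n)_*S^k$ as comodules for some $k$. The action of the centre of $\mathbb S$ on the Morava module of $X$ forces $k=0$.

So $Y$ defines a class in $\pi_{-1}\operatorname{Tot}gl_1(E^{\wedge\bullet+1})$, formed with uncompleted smash products, whose algebraic invariant is trivial. By sparseness, as in §2, it lifts to $\pi_{-1}\operatorname{Tot}\tau_{\ge q-1}gl_1(E^{\wedge\bullet+1})$. Hence $\operatorname{ev}X$ comes from
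$$\operatorname{Ext}^{q+1,q}_{E(n)_*E(n)}(E(n)_*,E(n)_*).$$
By the height one change of rings theorem, $v_1^{-1}\operatorname{Ext}^{s}_{E(n)_*E(n)}(E(n)_*,E(n)_*/p)=0$ for $s>1$. So $\phi(\operatorname{ev}X)=0$, a contradiction. ∎

## References

- [BBG+] A. Beaudry, I. Bobkova, P. Goerss, H.-W. Henn, V.-C. Pham, V. Stojanoska, *The exotic K(2)-local Picard group at the prime 2*, arXiv:2212.07858.
- [BGH] A. Beaudry, P. Goerss, H.-W. Henn, *Chromatic splitting for the K(2)-local sphere at p = 2*, Geom. Topol. 26 (2022).
- [BGHS] A. Beaudry, P. Goerss, M. Hopkins, V. Stojanoska, *Dualizing spheres for compact p-adic analytic groups and duality in chromatic homotopy*, Invent. Math. 229 (2022).
- [BMR+] T. Barthel, L. Mann, R. Ray, T. Schlank, A. Senger, J. Weinstein, X. Zhou, *On the chromatic splitting conjecture in coheight 1*, arXiv:2611.27879.
- [BSSW] T. Barthel, T. Schlank, N. Stapleton, J. Weinstein, *On Hopkins' Picard group*, arXiv:2407.20958.
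- [CDHN] P. Colmez, G. Dospinescu, J. Hauseux, W. Nizioł, *p-adic étale cohomology of period domains*, arXiv:2001.06809.
- [CZ] D. Culver, N. Zhang, *Exotic Picard groups and chromatic vanishing via the Gross–Hopkins duality*, arXiv:2203.09455.
- [DL] A. Dotto, B. V. Le Hung, *Cohomology of p-adic Chevalley groups*, arXiv:2507.13500.
- [GHMR] P. Goerss, H.-W. Henn, M. Mahowald, C. Rezk, *On Hopkins' Picard groups for the prime 3 and chromatic level 2*, J. Topol. 8 (2015).
- [HLS] D. Heard, G. Li, X. D. Shi, *Picard groups and duality for Real Morava E-theories*, arXiv:1810.05439.
- [HMS] M. Hopkins, M. Mahowald, H. Sadofsky, *Constructions of elements in Picard groups*, Contemp. Math. 158 (1994).
- [HS] M. Hovey, H. Sadofsky, *Invertible spectra in the E(n)-local stable homotopy category*, J. London Math. Soc. 60 (1999).
- [La] E. Lau, *Smoothness of the truncated display functor*, J. Amer. Math. Soc. 26 (2013).
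- [Ma] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).
- [MS] A. Mathew, V. Stojanoska, *The Picard group of topological modular forms via descent theory*, Geom. Topol. 20 (2016).
- [OAI] OpenAI, *Filtered chromatic splitting at generic primes*, preprint, September 2026, github.com/openai/math.
- [Or] S. Orlik, *The cohomology of period domains for reductive groups over local fields*, Invent. Math. 162 (2005).
- [S1] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).
- [S2] P. Scholze, *On the p-adic cohomology of the Lubin–Tate tower*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
- [So] C. Sorensen, *Hochschild cohomology and p-adic Lie groups*, Münster J. Math. 14 (2021).
- [SW] P. Scholze, J. Weinstein, *Moduli of p-divisible groups*, Cambridge J. Math. 1 (2013).
- [We] J. Weinstein, *Semistable models for modular curves of arbitrary level*, arXiv:1010.4241.
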